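\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\on}{\operatorname}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ot}{\otimes}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Hom}{\on{Hom}}

\begin{document}

\title{Quantization of arbitrary modified dynamical $r$-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

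\begin{abstract}
Let $\g$ be a finite dimensional Lie algebra and $Z\in\wedge^3(\g)^\g$.
We construct an associator $\Phi_Z$ such that every modified dynamical
$r$-matrix $\rho$ for $(\g,Z)$, over any subalgebra $\h\subset\g$, is the
classical limit of a dynamical twist $J$ associated to $\Phi_Z$. This proves
a conjecture of Enriquez and Etingof. The coefficients of $J$ are universal
polynomials in $\la$ and the derivatives of $\rho$, so $J$ is regular wherever
$\rho$ is. When $Z$ comes from $t\in S^2(\g)^\g$, any Lie associator can be used,
and we obtain quantum dynamical $R$-matrices for all quasitriangular dynamical
$r$-matrices. The proof embeds $\g$ into the dual of a free Lie algebra, where
$\rho$ becomes gauge equivalent to a constant.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{EE1}, Enriquez and Etingof quantized the Alekseev-Meinrenken
dynamical $r$-matrix of a pair $(\g,Z)$, whose base is $\h=\g$.
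They conjectured (\cite{EE1}, Conjecture 4.3) that every modified dynamical
$r$-matrix, over any $\h\subset\g$, has a formal twist quantization in the
sense of Xu \cite{Xu}.

Several cases have been treated. For $\h=0$, the problem is that of
quantizing coboundary Lie bialgebras; see Etingof and Kazhdan \cite{EK} for the
quasitriangular case and Enriquez and Halbout \cite{EH} for the general one.
For $Z=0$, the conjecture was proved by Calaque \cite{C} for formal $r$-matrices when $\h$ has an
invariant complement in $\g$, and by Alekseev and Calaque \cite{AC} for
symplectic $r$-matrices. Halbout \cite{H} treated abelian bases with an invariant
complement, assuming that $Z$ comes from a constant $r$-matrix and allowing
a deformation of $\g$. Explicit families were quantized in \cite{ESS,EN,DM,EE2}.

In this paper, we prove the conjecture with no hypothesis on $\g$, $\h$, $Z$ or $\rho$.

More precisely, we construct one associator $\Phi_Z$ which serves for all $\h$
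and $\rho$, and a twist $J$ whose coefficients are differential
polynomials in $\rho$ (Theorem \ref{main}). So the result holds for holomorphic,
meromorphic and smooth $r$-matrices as well as for formal ones, and quantization
creates no new singularities. Up to gauge equivalence, our formula yields all
dynamical twists associated to $\Phi_Z$ (Proposition \ref{all}).

In the case of a pair $(\g,t)$, we can replace $\Phi_Z$ with any Lie associator, and
so we quantize all quasitriangular dynamical $r$-matrices (Theorem \ref{qt}).
For the Alekseev-Meinrenken $r$-matrix, this gives a twist which is holomorphic on
the whole domain of the $r$-matrix. In \cite{EE1}, Theorem 6.1, holomorphy is
obtained when the eigenvalues of $\on{ad}t^\vee(\la)$ lie in a strip.

The main idea is to embed $\g$ into the Lie bialgebra $\gh$ dual to the free Lie
algebra on $\g^*$. Free Lie algebras have no cohomology in degrees $\ge2$. It follows that
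$Z$ is cancelled by a constant element $f$ of $\wedge^2(\gh)$, and that $f+\rho$ is
gauge equivalent to $0$. This is close in spirit to the vertex-IRF transformations of
\cite{EN}. The gauge transformation defines a morphism of commutative algebras,
equivariant under the double of $\gh$, and this morphism needs no
deformation in the Drinfeld category.

The categorical tools come from earlier work. Commutative (co)algebras in
Drinfeld categories are used as in \cite{EK,LS,Se}. The use of free modules and of a
deformed idempotent is due to Sak\'alo\v s and \v Severa \cite{SS}. The passage from a
quantum moment map to a dynamical twist follows \cite{AC}.

We note that \cite{EE1} contains a second conjecture (Conjecture 4.6), on all
quasi-Poisson manifolds with a free action. We obtain it only for the manifolds
$X_\rho$ attached to dynamical $r$-matrices.

\section{Dynamical $r$-matrices and dynamical twists}

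We work over $\CC$, and fix a finite dimensional Lie algebra $\g$, an element
$Z\in\wedge^3(\g)^\g$, and a subalgebra $\h$. Let $(h_j)$, $(\alpha^j)$ be dual bases
of $\h$ and $\h^*$.

\subsection{Functions on $\h^*$}

Let $\cO$ be any commutative algebra containing $S(\h)$, with commuting
derivations $\partial_j$ which extend $\partial/\partial h_j$. Examples are the
formal series at a point of $\h^*$, and the holomorphic or meromorphic functions on
an open set (or smooth functions, given a real form of $\h$).
An identity between polydifferential operators in the $\partial_j$ holds on $\cO$
as soon as it holds on $S(\h)$. In particular, the PBW star-product $*$ is defined
and associative on $\cO[[\hbar]]$.

The Lie algebra $\q=\h\ltimes\h^*$ acts on $\cO$ by
$x_\cO=\sum_j[x,h_j]\partial_j$ for $x\in\h$, and $\alpha^j_\cO=-\partial_j$. Note that
\begin{equation}\label{skew}
\textstyle\sum_j (h_j)_\cO(b)\,\alpha^j_\cO(b')\ \text{ is skew-symmetric in } b,b'\in\cO.
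\end{equation}

\subsection{Twist quantization}\label{defs}

An {\it associator} is an element $\Phi=1+\hbar^2\Phi_2+\cdots$ of
$(U(\g)^{\ot3})^\g[[\hbar]]$ which satisfies the counit axiom and the pentagon equation
$\Phi^{1,2,34}\Phi^{12,3,4}=\Phi^{2,3,4}\Phi^{1,23,4}\Phi^{1,2,3}$.
It {\it quantizes} $Z$ if $\on{Alt}(\Phi_2)=Z$, where $\on{Alt}$ is the signed sum over $S_3$.
We set $\on{CYB}(\rho)=[\rho^{1,2},\rho^{1,3}]+[\rho^{1,2},\rho^{2,3}]+[\rho^{1,3},\rho^{2,3}]$.

\begin{definition} (\cite{Xu,EE1})
A {\it modified dynamical $r$-matrix} is an element $\rho\in(\wedge^2(\g)\ot\cO)^\h$ such that
\begin{equation}\label{CDYBE}
\on{CYB}(\rho)-\textstyle\sum_j(h_j^1\partial_j\rho^{2,3}-h_j^2\partial_j\rho^{1,3}
+h_j^3\partial_j\rho^{1,2})=Z.
\end{equation}
A {\it dynamical twist associated to $\Phi$} is an element $J=1+\hbar j+\cdots$ of
$(U(\g)^{\ot2}\ot\cO)^\h[[\hbar]]$ such that
\begin{equation}\label{DTE}
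J^{12,3}(\la)*J^{1,2}(\la+\hbar h^3)=\Phi^{-1}J^{1,23}(\la)*J^{2,3}(\la).
\end{equation}
Here $b(\la+\hbar h)=\sum_n\frac{\hbar^n}{n!}\sum h_{j_1}\cdots h_{j_n}\ot
\partial_{j_1}\cdots\partial_{j_n}b$. The twist {\it quantizes} $\rho$ if $j-j^{2,1}=\rho$.
\end{definition}

We will use two standard computations.

(a) Let $J=1+\hbar\rho/2+O(\hbar^2)$, with $\rho$ skew-symmetric. Subtract the left side
of (\ref{DTE}) from the right side, and apply $\on{Alt}$ to the coefficient of $\hbar^2$.
The result is the left side of (\ref{CDYBE}) minus $\on{Alt}(\Phi_2)$
(cf.\ \cite{EE1}, Proposition 4.1).

(b) If $\Gamma\in(U(\g)^{\ot2})^\g[[\hbar]]$ is invertible, then the pentagon equation and
(\ref{DTE}) are preserved by $(\Phi,J)\mapsto(\Phi^\Gamma,\Gamma J)$, where
$\Phi^\Gamma=\Gamma^{1,23}\Gamma^{2,3}\Phi(\Gamma^{12,3}\Gamma^{1,2})^{-1}$.

\subsection{Drinfeld categories}\label{drcat}

Fix a Lie associator $\Psi$ \cite{Dr}. Let $\mathfrak a$ be a Lie algebra with an invariant
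symmetric tensor $\Omega$. The Drinfeld category of $\mathfrak a$-modules has morphisms
$\Hom_{\mathfrak a}(V,W)[[\hbar]]$, associativity constraint
$$\Psi_{\mathfrak a}=\Psi(\hbar\Omega^{1,2},\hbar\Omega^{2,3})=1+O(\hbar^2):\
(V\ot V')\ot V''\to V\ot(V'\ot V''),$$
and mutually inverse braidings $\beta^\pm=\sigma e^{\pm\hbar\Omega/2}$, where $\sigma$ is the
flip. We omit the associativity constraints when composing morphisms.

A commutative $\mathfrak a$-algebra whose product $m$ satisfies $m\Omega=0$ is a commutative
algebra in the Drinfeld category, with the same product. The dual statement holds for
coalgebras (\cite{Se}, Section 4). Since $\Psi$ is group-like,
$\Psi_{\mathfrak a\oplus\mathfrak b}=\Psi_{\mathfrak a}\Psi_{\mathfrak b}$.

\section{Dynamical $r$-matrices and free Lie algebras}

\subsection{The Lie bialgebra $\gh$}

Let $\f=\bigoplus_{n\ge1}\f_n$ be the free Lie algebra on $\f_1=\g^*$. The cobracket of
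$\g^*$ extends uniquely to a $1$-cocycle $\f\to\wedge^2(\f)$. Its co-Jacobi expression is
again a $1$-cocycle and vanishes on $\f_1$, so $\f$ is a Lie bialgebra.

Let $\gh=\f^*=\prod_{n\ge1}\gh_n$. Then $\gh_1=\g$ and
$[\gh_m,\gh_n]\subset\gh_{m+n-1}$. So $\gh=\g\ltimes\n$, where $\n=\gh_{\ge2}$ is the Lie
algebra of a prounipotent group $N$. Let $\p=\gh\oplus\f$ be the double, with its invariant
form $\langle\,,\rangle$. We have
\begin{equation}\label{weights}
[\gh_m,\f_n]\subset\f_{n-m+1}\oplus\gh_{m-n},
\end{equation}
where terms with index $\le0$ are zero. Give $\gh_n$ weight $n$ and $\f_n$ weight $-n$.
Then $\on{ad}(\gh_m)$ raises the weight by at least $m-1$. The subalgebra $\g$ preserves
$\f$, and acts on it by the derivations extending the coadjoint action on $\g^*$.

\subsection{A differential graded Lie algebra}

For $\xi\in\f$, set $\xi_\cO=(\xi|_\h)_\cO$. In this way the subalgebra
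$\h\oplus\f\subset\p$ acts on $\cO$. Let $C^k$ be the space of skew-symmetric $k$-forms on
$\f$ with values in $\cO$. It is the weight completion of $\cO\ot\wedge^k(\gh)$, so
$C^\bullet$ carries an $\cO$-linear Schouten bracket, with
$\frac12[\phi,\phi]=\on{CYB}(\phi)$ for $\phi\in C^2$.

The Chevalley-Eilenberg differential is $d=d_0+d_1$. Here $d_0$ is the differential for
trivial coefficients, which preserves the weight, and $d_1=\sum h_j\wedge\alpha^j_\cO$
raises the weight by $1$. The map $d_0$ is a derivation of the bracket, because $\f$ is a
Lie bialgebra. By (\ref{skew}), $d_1$ is a derivation of the bracket on $\h$-invariants
(\cite{C}, Proposition 1.1). So $(C^\bullet)^\h[1]$ is a differential graded Lie algebra.
Since $\f$ is free,
\begin{equation}\label{acyclic}
d_0\text{ is acyclic in each weight }n\ge2.
\end{equation}

For $\phi\in C^2$ and $\xi\in\f$, set $e^\phi_\xi=\xi+\phi(\xi)$, where
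$\phi(\xi)=\phi(\xi,\cdot)\in C^1$. These elements are mutually orthogonal.
The invariance of the form gives, for $u\in C^1$,
\begin{equation}\label{forms}
\begin{aligned}
\langle[e^\phi_\xi,e^\phi_\eta],e^\phi_\zeta\rangle&=(d_0\phi+\on{CYB}(\phi))(\xi,\eta,\zeta),\\
\langle[e^\phi_\xi,e^\phi_\eta],u\rangle&=([u,\phi]-d_0u)(\xi,\eta).
\end{aligned}
\end{equation}

\subsection{The subalgebra attached to $Z$}

\begin{lemma}\label{f}
There is a $\g$-invariant $2$-form $f:\wedge^2(\f)\to\CC$, with components of weight
$\ge3$, such that $d_0f+\on{CYB}(f)=-Z$.
\end{lemma}

{\em Proof.} Start with $f=0$. Suppose that $f$ is invariant and that
$\Theta=d_0f+\frac12[f,f]+Z$ has weight $\ge n$. We have $d_0Z=0$, and $[f,Z]=0$ by
invariance. Hence $d_0\Theta+[f,\Theta]=0$, and so $d_0\Theta_n=0$.
The scalar forms of weight $n$ make up a finite dimensional complex of algebraic
$GL(\g)$-modules. By (\ref{acyclic}) and complete reducibility, this complex has an
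equivariant contracting homotopy. Thus $\Theta_n=-d_0f_n$ with $f_n$ $\g$-invariant.
Replace $f$ by $f+f_n$ and continue.
\hfill\qed\medskip

Fix such an $f$, and write $e_\xi=e^f_\xi$. For $x\in\g$ we have $[x,e_\xi]=e_{[x,\xi]}$,
hence $\langle x,[e_\xi,e_\eta]\rangle=0$. Together with (\ref{forms}), this gives
\begin{equation}\label{cbracket}
[e_\xi,e_\eta]=e_\zeta-Z(\xi,\eta,\cdot)\quad\text{for some }\zeta\in\f_{\ge2}.
\end{equation}
So $\cc=\g\oplus\{e_\xi\,|\,\xi\in\f\}$ is a Lie subalgebra, and $\p=\cc\oplus\n$.

\subsection{The gauge transformation attached to $\rho$}

The group $N(\cO)$ acts by conjugation on the Lie algebra
$(\bigoplus_j\cO\partial_j)\ltimes(C^1\oplus\cO\ot\f)$. This action is $\cO$-linear.

\begin{proposition}\label{gauge}
Let $\rho$ be a modified dynamical $r$-matrix. There is $q\in N(\cO)$ such that:

1) $q(y_\cO+y)q^{-1}\in y_\cO+\cO\ot\cc$ for all $y\in\h\oplus\f$;

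2) $q^{-1}\xi q=\xi-\rho(\xi)$ modulo weight $\ge2$, for $\xi\in\f_1$.
\end{proposition}

{\em Proof.} For $\phi\in(C^2)^\h$, define an $\cO$-linear map $k_\phi$ on
$\cO\ot(\h\oplus\f)$ by
$$k_\phi(x)=x_\cO+x\quad(x\in\h),\qquad k_\phi(\xi)=\xi_\cO+e^\phi_\xi\quad(\xi\in\f),$$
and let $K_\phi$ be its image. Let $u\in(\cO\ot\gh_n)^\h$, $n\ge2$, and let $\phi(s)$ be a
trajectory of the gauge flow $\dot\phi=[u,\phi]-du$. It is polynomial in $s$ in each
weight. We claim that
\begin{equation}\label{flow}
e^{s\on{ad}u}K_{\phi(0)}=K_{\phi(s)}.
\end{equation}

For $\xi\in\f$, let $\xi'$ be the $\f$-component of $[\xi,u]$, and let
$x_\xi=-\sum_j\partial_j(u(\xi))\ot h_j$. By the invariance of $u$, for $y\in\h\subset\cO$ we have
$$\xi'_\cO(y)=\langle\xi,[y,u]\rangle=-y_\cO(u(\xi))=-(x_\xi)_\cO(y).$$
So $(\xi'+x_\xi)_\cO=0$. Next, $[k_\phi(\xi),u]-e^\phi_{\xi'}$ lies in $C^1$. By
(\ref{forms}), its pairing with $e^\phi_\eta$ is
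$$\xi_\cO(u(\eta))-\langle[e^\phi_\xi,e^\phi_\eta],u\rangle
=(du-[u,\phi])(\xi,\eta)+\langle x_\xi,\eta\rangle.$$
Therefore $\on{ad}(u)\circ k_\phi=\frac{d}{ds}k_\phi-k_\phi\circ L$, where $L$ is the
$\cO$-linear map given by $L(\xi)=\xi'+x_\xi$ and $L(\h)=0$. This map is independent of
$\phi$, and locally nilpotent by (\ref{weights}). So
$e^{s\on{ad}u}k_{\phi(0)}=k_{\phi(s)}e^{-sL}$, which proves (\ref{flow}).

Set $\phi^{(2)}=f+\rho$. Equation (\ref{CDYBE}) reads $d\rho+\on{CYB}(\rho)=Z$, and
$[f,\rho]=0$ because $f$ is $\g$-invariant. So $\phi^{(2)}$ solves the Maurer-Cartan equation
$d\phi+\frac12[\phi,\phi]=0$.

Let $\phi^{(n)}$ be an invariant solution of weight $\ge n$, where $n\ge 2$. Its component
of weight $n$ is $d_0$-closed. By (\ref{acyclic}) this component equals $-d_0u_n$ for a
unique $u_n\in\cO\ot\gh_n$, which is invariant by uniqueness. The flow of $u_n$ for time $-1$
takes $\phi^{(n)}$ to an invariant solution $\phi^{(n+1)}$ of weight $\ge n+1$.

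By (\ref{flow}), conjugation by $e^{u_2}\cdots e^{u_n}$ takes $k_{\phi^{(n+1)}}(y)$ into
$K_{f+\rho}$. Since $\rho$ takes values in $\wedge^2(\g)$, the result lies in
$y_\cO+\cO\ot\cc$. This set is closed in the weight topology, so $q=e^{u_2}e^{u_3}\cdots$
satisfies 1). Statement 2) follows from (\ref{weights}) and from
$\langle[u_2,\xi],\eta\rangle=u_2([\xi,\eta])=\rho(\xi,\eta)$.
\hfill\qed

\section{A twist for the Lie algebra $\h\ltimes\h^*$}

Equip $\q$ with the tensor $\Omega_\q=r_\h+r_\h^{2,1}$, where $r_\h=\sum h_j\ot\alpha^j$.
We need the following properties of the twist of \cite{EK} in this case.

\begin{lemma}\label{F}
There is an $\h$-invariant counital element $F=1+\frac\hbar2r_\h+O(\hbar^2)$ of
$U(\q)^{\ot2}[[\hbar]]$ with the following properties, where $v,v'$ are vectors in $\q$-modules.

1) $\Psi_\q F^{12,3}F^{1,2}=F^{1,23}F^{2,3}$, and $F$ fixes $v\ot v'$ if $v$ and $v'$ are
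$\h$-invariant.

2) The element $R=(F^{2,1})^{-1}e^{\hbar\Omega_\q/2}F$ fixes $v\ot v'$ if $v$ is
$\h$-invariant. For any $v$ and any $x\in\h\subset\cO$, we have
$R^{-1}(v\ot x)=v\ot x+\hbar\,xv\ot1$.
\end{lemma}

{\em Proof.} Let $\h$ act on $O=U(\h)^*$ by $(xo)(u)=o(ux)$, and let $\h^*$ act by zero.
Then $O$ is a commutative algebra in the Drinfeld category of $\q$. Evaluation at $1$
identifies $(V\widehat\ot O)^\h$ with $V$. Consider the map
$$(V\widehat\ot O)\ot(V'\widehat\ot O)\to(V\ot V')\widehat\ot O$$
given by $\beta^-_{O,V'}$ followed by the product of $O$. On $\h$-invariants it induces a
natural endomorphism $F$ of $V\ot V'$, with first order term $\frac\hbar2r_\h$.
These maps are associative and unital, and $\Omega_\q$ kills the tensor product of two
$\h$-invariant vectors. This gives the equation in 1) and counitality.
The second assertion of 1) holds because an invariant vector $v$ corresponds to $v\ot1$.

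The action $o(u)\mapsto-o(xu)$ of $\h$ on $O$ is by derivations, commutes with $\q$, and
induces the given action on $V$. So $F$ is $\h$-invariant. Grade $U(\q)$ by $\deg\h=0$,
$\deg\h^*=1$. By construction, the coefficient of $\hbar^n$ in $F$, and hence the
coefficient $R_n$ in $R$, has degree $n$.

Let us prove 2). We have $R_1=r_\h$. The coproduct $\Delta'=F^{-1}\Delta F$ coincides with
$\Delta$ on $U(\h)$, and the hexagon equations become
$$(\Delta'\ot1)R=R^{1,3}R^{2,3},\qquad(1\ot\Delta')R=R^{1,3}R^{1,2}.$$
We show by induction that $R_n\in U(\h)\ot U(\q)$. Let $n\ge2$, and let $R'_n$ be the part
of $R_n$ whose first factor has positive degree. By the induction hypothesis, the
two equations imply that $R'_n$ is primitive in each factor. So $R'_n\in\h^*\ot\q$, and since
its degree is $n\ge2$, it lies in $\h^*\ot\h^*$. By 1), $R$ fixes the vector $1\ot1$ of
$(U(\q)/U(\q)\h)^{\ot2}=S(\h^*)^{\ot2}$. Hence $R'_n=0$.

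The first assertion of 2) now follows from $(\eps\ot1)R=1$. Moreover, the second factor of the
coefficient of $\hbar^n$ in $R^{-1}$ has degree $n$, so it kills $x$ if $n\ge2$.
The second assertion follows, as $r_\h(v\ot x)=-xv\ot1$.
\hfill\qed

\section{The associator of a pair $(\g,Z)$}

Nothing in this section depends on $\h$ or $\rho$.

\subsection{Smooth modules}

Let $I_w\subset U(\n)$ be the ideal spanned by the products $\gh_{\ge m_1}\cdots\gh_{\ge m_k}$ with
$m_i\ge2$ and $\sum(m_i-1)\ge w$. A vector in a $\p$-module is {\it smooth} if it is killed by some
$I_w$. Smooth vectors form a submodule, by (\ref{weights}) and the identity
\begin{equation}\label{uy}
uy=\textstyle\sum(\on{ad}(u_{(1)})y)\,u_{(2)}\qquad(u\in U(\gh),\ y\in\p).
\end{equation}
The group $N$ acts rationally on every smooth module.

Let $(\xi^i)$ be a homogeneous basis of $\f$, let $(a_i)$ be the dual family in $\gh$, and set
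$e^i=e_{\xi^i}$. The sums
$$r_f=\textstyle\sum a_i\ot e^i,\qquad
\Omega_\p=\sum(a_i\ot\xi^i+\xi^i\ot a_i)=r_f+r_f^{2,1}$$
are finite on each vector of a tensor product of smooth modules. The first commutes with $\g$,
and the second with $\p$. Let $\cC$ be the Drinfeld category of smooth modules
(they are $\f$-dimodules in the sense of \cite{Se}, Section 5).

Let $M=U(\p)/U(\p)\gh$. It is a cocommutative coalgebra in $\cC$, since $\Omega_\p$ kills
$1_M\ot1_M$. Let $A$ be the algebra of smooth vectors in $\Hom_\cc(U(\p),\CC)$, where
$(y\gamma)(u)=\gamma(uy)$. Let $\eps:A\to\CC$ be the evaluation at $1$, so that $\eps\circ y=0$
for $y\in\cc$. The $\p$-equivariant map $m\Omega_\p:A\ot A\to A$ is killed by $\eps$, so it is zero.
Thus $A$ is a commutative algebra in $\cC$.

Since $\p=\cc\oplus\n$, $A$ is the algebra of polynomial functions on $N$. Frobenius reciprocity
gives, for smooth $V$ and $W$,
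\begin{equation}\label{frob}
\Hom_\p(M\ot V,W\ot A)=\Hom_{\gh}(V,W\ot A)=\Hom_\g(V,W).
\end{equation}
This bijection takes $\psi$ to the map $\bar\psi:v\mapsto(1\ot\eps)\psi(1_M\ot v)$.

\subsection{A deformation of the category of $\g$-modules}

Recall that the free modules over a commutative algebra in the Drinfeld center of a monoidal
category form a monoidal category. The dual statement holds for coalgebras. We use this twice.

First, let $\cD$ have the objects of $\cC$, with $\Hom_\cD(V,W)=\Hom_\cC(M\ot V,W)$. Morphisms are
composed using the coproduct of $M$. They are tensored using the coproduct followed by
$\beta^+_{M,V}:M\ot M\ot V\ot V'\to M\ot V\ot M\ot V'$. The counit gives a monoidal functor
$\cC\to\cD$.

For any $Y$, the half-braiding $\beta^-_{Y,V}$ is natural in $V\in\cD$. Indeed, for
$\psi:M\ot V\to W$, we have on $M\ot Y\ot V$
$$\beta^-_{Y,W}(1\ot\psi)(\beta^+_{M,Y}\ot1)
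=(\psi\ot1)(1\ot\beta^-_{Y,V})(\beta^-_{Y,M}\beta^+_{M,Y}\ot1)
=(\psi\ot1)(1\ot\beta^-_{Y,V}).$$
So $(A,\beta^-)$ is a commutative algebra in the center of $\cD$.

Second, let $\cG$ have the same objects, with $\Hom_\cG(V,W)=\Hom_\cD(V,W\ot A)$. Morphisms are
composed using the product of $A$. They are tensored using
$\beta^-_{A,W'}:W\ot A\ot W'\ot A\to W\ot W'\ot A\ot A$ followed by the product.

By (\ref{frob}), $\Hom_\cG(V,W)=\Hom_\g(V,W)[[\hbar]]$. Composition in $\cG$ involves no
braiding, so modulo $\hbar^2$ it is the usual composition of $\g$-maps. It is exactly the usual
composition if one of the two morphisms comes from $\cC$.

\begin{lemma}\label{tensor}
Modulo $\hbar^2$, the tensor product of $\psi$ and $\psi'$ in $\cG$ corresponds to
$(1+\frac\hbar2r_f)(\bar\psi\ot\bar\psi')(1-\frac\hbar2r_f)$.
\end{lemma}

{\em Proof.} We use $\Omega_\p=r_f+r_f^{2,1}$, $a_i1_M=0$, $\eps\circ e^i=0$, and the
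equivariance of $\psi,\psi'$. The braiding $\beta^+_{M,V}$ contributes
$\frac\hbar2\sum\bar\psi a_i\ot[e^i,\bar\psi']$, and $\beta^-_{A,W'}$ contributes
$-\frac\hbar2\sum[\bar\psi,a_i]\ot e^i\bar\psi'$. The sum is
$\frac\hbar2[r_f,\bar\psi\ot\bar\psi']$.
\hfill\qed

\subsection{Construction of $\Phi_Z$}\label{assoc}

Consider the smooth module $V_0=U(\p)/U(\p)\n=U(\f)\ot U(\g)$. The right multiplications
$\mu_x$, $x\in\g$, are endomorphisms of $V_0$ in $\cC$. The counit of $U(\f)$ defines a projection
$\pi$ of $V_0$ onto $U(\g)$, which commutes with the left and right actions of $\g$.

In $\cG$ we have $\pi\circ\pi=\pi+O(\hbar^2)$. So there is an idempotent $\pi'=\pi+O(\hbar^2)$
of $\on{End}_\cG(V_0)$ which is an $\hbar$-adic limit of polynomials in $\pi$. It commutes
with the $\mu_x$. From now on we replace $\cG$ by its idempotent completion, and we let $E$ be
the image of $\pi'$.

For $Y\in\cG$, set $\omega(Y)=\Hom_\cG(E,Y)$. This is a topologically free $\CC[[\hbar]]$-module,
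on which $\g$ acts by $xw=w\circ\mu_x$. If $Y$ is the image of an idempotent on $V$, then
$\omega(Y)/\hbar\omega(Y)$ is the image $Y_0\subset V$ of the reduction of this idempotent.
In particular, $\omega(E)=U(\g)[[\hbar]]$, with $1$ corresponding to $\on{id}_E$.

View $(1+\frac\hbar2r_f)\Delta\pi:V_0\to V_0\ot V_0$ as a morphism of $\cG$, and compose it on the
two sides with $\pi'\ot\pi'$ and $\pi'$. We get a morphism $\delta:E\to E\ot E$ such that
$\delta\mu_x=(\mu_x\ot1+1\ot\mu_x)\delta$. By Lemma \ref{tensor},
\begin{equation}\label{delta}
\bar\delta=(1+\tfrac\hbar2r_f)\Delta\pi+O(\hbar^2).
\end{equation}
The map $w\ot w'\mapsto(w\ot w')\circ\delta$ is natural and $\g$-equivariant, and it is
the identity modulo $\hbar$. We use it to identify $\omega(Y)\widehat\ot\omega(Y')$ with
$\omega(Y\ot Y')$.

The associativity constraint of $\cG$ then becomes a natural $\g$-equivariant endomorphism of
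$\omega(Y)\widehat\ot\omega(Y')\widehat\ot\omega(Y'')$. By naturality, it is the action of an
element $\Phi_0\in(U(\g)^{\ot3})^\g[[\hbar]]$, which satisfies the pentagon equation.
By Lemma \ref{tensor} and (\ref{delta}), both $(\delta\ot1)\delta$ and $(1\ot\delta)\delta$ equal
$$(1+\tfrac\hbar2(r_f^{1,2}+r_f^{1,3}+r_f^{2,3}))(\Delta\ot1)\Delta\pi$$
modulo $\hbar^2$. Hence $\Phi_0=1+O(\hbar^2)$.

Finally, apply the counit to the factors $2$ and $3$ of the pentagon equation. This gives
$(1\ot\eps\ot1)\Phi_0=z\ot z'$, where $z,z'=1+O(\hbar^2)$ are central elements with counit $1$.
Set $\Gamma=z\ot z'^{-1}$ and $\Phi_Z=\Phi_0^\Gamma$. Then $(1\ot\eps\ot1)\Phi_Z=1$, so
$\Phi_Z$ is an associator.

\section{Dynamical twists for the pairs $(\g,Z)$}

\subsection{Existence of quantization}

\begin{theorem}\label{main}
1. The associator $\Phi_Z$ quantizes $Z$. For any $\h$ and $\cO$, any modified dynamical
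$r$-matrix $\rho\in(\wedge^2(\g)\ot\cO)^\h$ is quantized by a dynamical twist
$$J=1+\hbar\rho/2+O(\hbar^2)\in(U(\g)^{\ot2}\ot\cO)^\h[[\hbar]]$$
associated to $\Phi_Z$.

2. One can take $J=J[\rho]=\sum\hbar^nJ_n[\rho]$, where $J_n$ is a polynomial in $\la$ and
finitely many partial derivatives of $\rho$, whose coefficients lie in $U(\g)^{\ot2}$ and do not
depend on $\rho$ or $\cO$. In particular, if $\rho$ is meromorphic, then so is $J$, and $J$ is
holomorphic wherever $\rho$ is.
\end{theorem}

By \cite{EE1}, Theorem 4.5 (see also \cite{AC}, Section 1), $J$ yields a quantization of the
quasi-Poisson manifold $X_\rho$.

\medskip\noindent
{\bf Remark.} One cannot replace $\Phi_Z$ by an arbitrary associator quantizing $Z$. For instance,
let $\g$ be abelian, $\h=0$, $Z=0$, and $\Phi=\exp(\hbar^4z)$ with $0\ne z\in\wedge^3(\g)$.
The logarithm of (\ref{DTE}) would make $z$ a co-Hochschild coboundary, which is impossible
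since $\on{Alt}(z)\neq0$.

\subsection{The algebra attached to $\rho$}

Let $P$ be the commutative algebra of smooth vectors in $\Hom_\f(U(\p),\cO)$, where
$(yp)(u)=p(uy)$. The Lie algebra $\q$ acts on $P$ by derivations commuting with $\p$:
$$(xp)(u)=x_\cO(p(u))-p(xu)\quad(x\in\h),\qquad(\alpha p)(u)=\alpha_\cO(p(u))\quad(\alpha\in\h^*).$$
Below, the action of $\h$ on $P$ always means this one.

The product $m$ of $P$ satisfies $m(\Omega_\p+\Omega_\q)=0$. By $\p$-equivariance, it suffices
to check this after evaluation at $1$. We have
$$m\Omega_\p(p\ot p')(1)=\textstyle\sum_j\big(p(h_j)\,\alpha^j_\cO(p'(1))+\alpha^j_\cO(p(1))\,p'(h_j)\big).$$
In $m\Omega_\q(p\ot p')(1)$ the same terms occur with the opposite sign, and the remaining
terms cancel by (\ref{skew}).

So $P$ is a commutative algebra in the Drinfeld category of $\p\oplus\q$. By Lemma \ref{F},
$m_P=m\circ F$ makes $P$ an associative algebra in $\cC$, on which $\h$ acts by derivations.
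For the braiding of $\cC$, we get
\begin{equation}\label{comm}
m_P\beta^+=m\,e^{\hbar\Omega_\p/2}F^{2,1}=m\,e^{-\hbar\Omega_\q/2}F^{2,1}=m_PR^{-1}.
\end{equation}

Let $q$ be as in Proposition \ref{gauge}. It acts on $A\ot\cO$ by an algebra automorphism.
Define $\kappa_0:A\to\cO$ and $\kappa:A\to P$ by
$$\kappa_0(\gamma)=\eps(q\gamma),\qquad\kappa(\gamma)(u)=\kappa_0(u\gamma).$$

\begin{lemma}\label{kappa}
The map $\kappa:A\to(P,m_P)$ is a morphism of algebras in $\cC$, with $\h$-invariant values. It is
central, in the sense that $m_P(\kappa\ot1)\beta^-_{P,A}=m_P(1\ot\kappa)$.
\end{lemma}

{\em Proof.} Let $y\in\h\oplus\f$. By Proposition \ref{gauge}, and since $\eps\circ\cc=0$,
$$\kappa_0(y\gamma)=\eps\big(q(y_\cO+y)(\gamma\ot1)\big)=y_\cO(\kappa_0(\gamma)).$$
For $y\in\f$, this says that $\kappa$ takes values in $P$. For $y\in\h$, it says that these values
are $\h$-invariant. The map $\kappa$ is $\p$-equivariant and multiplicative for $m$. By
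Lemma \ref{F}, 1), it is multiplicative for $m_P$. By (\ref{comm}) and Lemma \ref{F}, 2), we have
$m_P\beta^+(\kappa\ot1)=m_P(\kappa\ot1)$, which is the last assertion.
\hfill\qed\medskip

Let $P^{(k)}\subset P$ be the ideal of elements which vanish on $U_{\le k}(\g)U(\n)$. Then
$P/P^{(k)}=U_{\le k}(\g)^*\ot\CC[N]\ot\cO$. By (\ref{uy}), all elements of $\p$ and $\q$ take
$P^{(k+1)}$ into $P^{(k)}$. From now on, tensor products involving $P$ are completed with respect
to this filtration. The operator $\Omega_\p$, the categories $\cC$ and $\cD$, and the above
identities extend to such products by continuity.

\subsection{A monoidal functor}

For a smooth module $V$, set
$$T(V)=\Hom_\cD(\CC,V\ot P)=(V\ot P)^{\gh}[[\hbar]]=(V\ot\cO)[[\hbar]].$$
The last identification is the evaluation at $1$. Its inverse takes $v$ to the function
$u\mapsto S(u)v$ on $U(\gh)$, where $S$ is the antipode. The action of $\q$ on $P$ induces
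an action on $T(V)$, in which $x\in\h$ acts by $x+x_\cO$ and $\alpha\in\h^*$ by $\alpha_\cO$.

For $\psi\in\Hom_\cG(V,W)$, $s\in T(V)$ and $s'\in T(V')$, define the following compositions in $\cD$:
\begin{align*}
T(\psi)s&=(1\ot m_P(\kappa\ot1))(\psi\ot1)s\in T(W),\\
s\cdot s'&=(1\ot1\ot m_P)(1\ot\beta^-_{P,V'}\ot1)(s\ot s')\in T(V\ot V').
\end{align*}

\begin{proposition}\label{T}
1) $T$ is a functor on $\cG$, and the product $s\cdot s'$ is natural, associative and unital.
The action of $\h$ commutes with all $T(\psi)$, and is by derivations of the product.

2) $T(\psi)=q^{-1}\bar\psi q+O(\hbar^2)$. Modulo $\hbar$, the product is the tensor product over $\cO$.
For constant vectors $v\in V$ and $v'\in V'$,
$$v\cdot v'=v\ot v'+\tfrac\hbar2\textstyle\sum a_iv\ot\xi^iv'+O(\hbar^2).$$

3) There is an $\h$-equivariant algebra isomorphism
$\theta=\on{id}+O(\hbar):(\cO[[\hbar]],*)\to T(\CC)$ such that, for $b\in\cO$ and $s\in T(V)$,
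\begin{equation}\label{shift}
\theta(b)\cdot s=\sum_{n\ge0}\frac{\hbar^n}{n!}\sum_{j_1,\dots,j_n}
(h_{j_1}\cdots h_{j_n}s)\cdot\theta(\partial_{j_1}\cdots\partial_{j_n}b).
\end{equation}
\end{proposition}

{\em Proof.} Proof of 1). $T$ is a functor because $\kappa$ is a morphism of algebras; it
extends to the idempotent completion. The product is associative and unital because $(P,\beta^-)$
is an algebra in the center of $\cD$.

To prove naturality, apply $\psi\ot1\ot\psi'\ot1$ to $s\ot s'$, and move the factors $A$ and $P$
across $W'$ by $\beta^-$. This gives a morphism $\CC\to W\ot W'\ot A\ot P\ot A\ot P$.
Multiplying the last four factors, we get $T(\psi)s\cdot T(\psi')s'$. If we first apply
$\beta^-_{P,A}$ to the middle two of them, we get $T(\psi\ot\psi')(s\cdot s')$, by the
naturality of $\beta^-$ in $\cD$. The results agree because $\kappa$ is central.
The assertions about $\h$ hold because $\h$ acts by derivations of $m_P$ and kills $\kappa(A)$.

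Proof of 2). The term $r_\h$ of $F$ kills $\kappa(A)\ot P$. So modulo $\hbar^2$, $T(\psi)$ is
the $\cO$-linear extension of $v\mapsto(1\ot\eps q)\psi(1_M\ot v)$. This map equals
$q^{-1}\bar\psi q$, because $v\mapsto\psi(1_M\ot v)$ is $N$-equivariant.

Let $s,s'$ correspond to constant vectors $v,v'$. The term $r_\h$ does not contribute to $s\cdot s'$,
since $\h^*s'=0$. The braiding contributes
$-\frac\hbar2\sum(s(a_i)\ot\xi^iv'+s(\xi^i)\ot a_iv')$, and we have $s(a_i)=-a_iv$, $s(\xi^i)=0$.

Proof of 3). Let $b\in T(\CC)$. We have
$\beta^-_{P,V}\ot1=(1\ot\beta^+_{P,P})\beta^-_{P,V\ot P}$, and $\beta^-_{P,V\ot P}$ takes $b\ot s$
to $s\ot b$, as $M$ is cocommutative. So by (\ref{comm}),
\begin{equation}\label{bs}
b\cdot s=\textstyle\sum(R's)\cdot(R''b),\qquad\text{where }R^{-1}=\sum R'\ot R''.
\end{equation}
In particular, Lemma \ref{F} gives
\begin{equation}\label{moment}
x\cdot s-s\cdot x=\hbar\,xs\qquad(x\in\h\subset\cO).
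\end{equation}

The product of $T(\CC)=\cO[[\hbar]]$ is $m\circ F$, which is a series of bidifferential
operators with polynomial coefficients. By (\ref{moment}), the identity of $\h$ extends to an
equivariant homomorphism $\theta=\sum\hbar^n\theta_n$ from $(S(\h)[[\hbar]],*)$ to
$(S(\h)[[\hbar]],\cdot)$, with $\theta_0=\on{id}$. Suppose that $\theta_k$ is a differential
operator for $k<n$. The relation $\theta(x*b)=x\cdot\theta(b)$ shows that the commutator of
$\theta_n$ with each coordinate $x$ is a differential operator. Hence $\theta_n$ is one as well.
So $\theta$ extends to an equivariant algebra isomorphism $(\cO[[\hbar]],*)\to T(\CC)$.

For $b=x^n$, (\ref{shift}) follows from (\ref{moment}) and the binomial formula. So it holds
for $b\in S(\h)$. It remains to check that, for fixed $s$ and in each order in $\hbar$, both sides are
differential operators in $b$. By (\ref{bs}), it suffices to do so for $s\cdot b$. Viewing $b$ as a
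map $M\to P$, we have
$$s\cdot b=(1\ot mF)(1\ot1\ot b)\Psi_\p(s\ot1_M).$$
In a given order, the value at $1$ depends only on the image of $\Psi_\p(s\ot1_M)$ in some
$V\ot(P/P^{(k)})\ot M$, which is a finite sum. Finally, for $u\in U(\f)=M$ and $z\in U(\q)$, the value of
$z\,b(u)$ at $1$ is $u_\cO z_\cO b$, which is differential in $b$.
\hfill\qed

\subsection{Proof of Theorem \ref{main}}\label{proof}

Proof of 1. Let $s\in T(E)$ be the image under $T(\pi')$ of the constant vector $1\in V_0$.
For $x\in\h$ we have $xs=T(\mu_x)s$, because this holds for the vector $1$, and $T(\pi')$ commutes
with both operators. Since $N$ fixes $U(\g)\subset V_0$ pointwise, Proposition \ref{T} gives
$s=1+O(\hbar^2)$.

For $Y\in\cG$, consider the natural map
$$\iota:\omega(Y)\widehat\ot\cO[[\hbar]]\to T(Y),\qquad w\ot b\mapsto(T(w)s)\cdot\theta(b).$$
It is $\h$-equivariant, because $x\,T(w)s=T(w\mu_x)s=T(xw)s$. Modulo $\hbar$ it is
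$q^{-1}:Y_0\ot\cO\to q^{-1}(Y_0\ot\cO)$, so it is bijective.
Define $J_0\in(U(\g)^{\ot2}\ot\cO)[[\hbar]]$ by
$$s\cdot s=\iota(J_0)\in T(E\ot E).$$
By naturality, for any $w\in\omega(Y)$ and $w'\in\omega(Y')$,
\begin{equation}\label{prod}
\iota(w)\cdot\iota(w')=\iota(J_0(w\ot w')).
\end{equation}
Applying $x\in\h$ to $s\cdot s$, we get $J_0\Delta(x)=\Delta(x)J_0+x_\cO J_0$. So $J_0$ is
$\h$-invariant. By (\ref{shift}) and (\ref{prod}),
$$(s\cdot s)\cdot s=\iota\big(J_0^{12,3}*J_0^{1,2}(\la+\hbar h^3)\big),\qquad
s\cdot(s\cdot s)=\iota\big(J_0^{1,23}*J_0^{2,3}\big).$$
The associativity constraint takes the first element to the second, and under $\iota$ it acts
by $\Phi_0$. So $(\Phi_0,J_0)$ satisfies (\ref{DTE}).

Let us compute the classical limit. In the following sums, $a_i$ runs over the basis of $\g$; the
other $a_i$ kill $1\in V_0$. For these indices $e^i-\xi^i\in\n$, since $f$ has weight $\ge3$.
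Using Proposition \ref{T}, 2), formula (\ref{delta}) and Proposition \ref{gauge}, 2), we find in
$V_0\ot V_0\ot\cO$, modulo $\hbar^2$,
\begin{align*}
s\cdot s&=1\ot1+\tfrac\hbar2\textstyle\sum a_i\ot\xi^i,\\
\iota(1\ot1)=T(\delta)s&=q^{-1}\big(1\ot1+\tfrac\hbar2\textstyle\sum a_i\ot\xi^i\big)
=1\ot1+\tfrac\hbar2\textstyle\sum a_i\ot(\xi^i-\rho(\xi^i)).
\end{align*}
The difference is $\hbar\rho/2$. So $J_0=1+\hbar\rho/2+O(\hbar^2)$.

Set $J=\Gamma J_0$, with $\Gamma$ as in Section \ref{assoc}. By Section \ref{defs} (b), $J$ is a
dynamical twist associated to $\Phi_Z$, and it quantizes $\rho$. Every pair $(\g,Z)$ has a
modified dynamical $r$-matrix with $\h=\g$, namely the Alekseev-Meinrenken one
(\cite{EE1}, Section 3). So $\Phi_Z$ quantizes $Z$, by Section \ref{defs} (a).

Proof of 2. Let $\cO^\sharp$ be the polynomial algebra over $S(\h)$ in symbols for the components
of $\rho$ and all their partial derivatives. Let $I$ be the smallest ideal which is stable under the
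$\partial_j$ and contains the equations of $\h$-invariance and (\ref{CDYBE}). If a solution exists,
then $I\cap S(\h)=0$. Apply 1 to the tautological solution over $\cO^\sharp/I$, and lift the
coefficients of $\hbar^n$, $n\ge2$, to $U(\g)^{\ot2}\ot\cO^\sharp$. This defines $J[\rho]$.
Any solution over $\cO$ is the image of the tautological one under a homomorphism of
$S(\h)$-algebras commuting with the $\partial_j$. Such a homomorphism preserves invariance and
(\ref{DTE}).
\hfill\qed

\subsection{Description of all quantizations}

Recall from \cite{EE1} that an invariant element $Q=1+O(\hbar)$ of $(U(\g)\ot\cO)[[\hbar]]$ acts on
dynamical twists by the gauge transformation
$J\mapsto Q^{12}*J*(Q^2)^{-1}*Q^1(\la+\hbar h^2)^{-1}$.

\begin{proposition}\label{all}
Any dynamical twist $J'$ associated to $\Phi_Z$ is gauge equivalent to $J[\rho_\hbar]$, for some solution
$\rho_\hbar\in(\wedge^2(\g)\ot\cO)^\h[[\hbar]]$ of (\ref{CDYBE}).
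\end{proposition}

{\em Proof.} The classical limit of $J'$ solves (\ref{CDYBE}) (\cite{EE1}, Proposition 4.1), so
$J[\,\cdot\,]$ is defined. Let $\rho_\hbar$ be invariant and solve (\ref{CDYBE}) modulo $\hbar^n$.
Then the elements of $I$ take values $O(\hbar^n)$ on $\rho_\hbar$. Hence $J[\rho_\hbar]$ is
invariant and satisfies (\ref{DTE}) modulo $\hbar^{n+2}$. Moreover, by Section \ref{defs} (a), $\rho_\hbar$
solves (\ref{CDYBE}) modulo $\hbar^{n+1}$ if $\on{Alt}$ kills the error of order $\hbar^{n+2}$ in
(\ref{DTE}).

Suppose that $J'=J[\rho_\hbar]+\hbar^{n+1}\eta+O(\hbar^{n+2})$; for $n=0$ this holds with
$\rho_\hbar=0$. Then $\eta$ is an invariant $2$-cocycle in the co-Hochschild complex of $U(\g)$.
This complex retracts equivariantly onto $\wedge^\bullet(\g)$. So after a gauge transformation
$1+\hbar^{n+1}v$, we may assume that $\eta\in(\wedge^2(\g)\ot\cO)^\h$.

Then $J'=J[\rho_\hbar+2\hbar^n\eta]$ modulo $\hbar^{n+2}$. Therefore the error of order
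$\hbar^{n+2}$ in (\ref{DTE}) for $J[\rho_\hbar+2\hbar^n\eta]$ is a coboundary, and $\on{Alt}$ kills it.
So $\rho_\hbar+2\hbar^n\eta$ solves (\ref{CDYBE}) modulo $\hbar^{n+1}$, and we conclude by induction.
\hfill\qed

\section{Dynamical twists and $R$-matrices for the pairs $(\g,t)$}

Let $t\in S^2(\g)^\g$ and $Z=\frac14[t^{1,2},t^{2,3}]$, and let $t^\vee:\g^*\to\g$ be the
map defined by $t$. The quasitriangular dynamical $r$-matrices for $(\g,t)$ are the elements
$r=\rho+t/2$, where $\rho$ is a modified dynamical $r$-matrix.

\begin{theorem}\label{qt}
Let $\Psi$ be any Lie associator, and let $r$ be a quasitriangular dynamical $r$-matrix for $(\g,t)$,
over any subalgebra $\h$.

1. There is a dynamical twist $J=1+\hbar r/2+O(\hbar^2)$ associated to
$\Psi_\g=\Psi(\hbar t^{1,2},\hbar t^{2,3})$. Its coefficients are polynomials in $\la$ and the
derivatives of $r$.

2. If $r$ is formal or meromorphic, then $(J^{2,1})^{-1}*e^{\hbar t/2}*J$ is a solution of the
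quantum dynamical Yang-Baxter equation which quantizes $r$. It is regular wherever $r$ is.
\end{theorem}

{\em Proof.} Proof of 1. We carry out the previous constructions with the given $\Psi$.
By Section \ref{defs} (b), it suffices to find an invariant element $D=1-\hbar t/4+O(\hbar^2)$ of
$U(\g)^{\ot2}[[\hbar]]$ with $\Phi_0=\Psi_\g^D$. We can then set $J=D^{-1}\Gamma^{-1}J[\rho]$.

For $\xi,\eta\in\g^*$ we have $Z(\xi,\eta,\cdot)=-\frac14[t^\vee\xi,t^\vee\eta]$. So by
(\ref{cbracket}), the map $\tau:\cc\to\g$ given by $\tau|_\g=\on{id}$ and
$\tau(e_\xi)=-\frac12t^\vee(\xi|_\g)$ is a Lie algebra homomorphism. Its kernel $\mathfrak k$ is a
complement to $\gh$ in $\p$.

Let $P_t$ be the algebra of smooth vectors in $\Hom_{\mathfrak k}(U(\p),\CC)$, filtered like $P$.
The formula $(xp)(u)=-p(xu)$ defines an action of $\g$ on $P_t$ which commutes with $\p$. Its
algebra of invariants is $A$. Since $p(e^i)=p(\tau(e^i))$, we have
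$$m\Omega_\p(p\ot p')(1)=-(p\ot p')(t),\qquad m\,t(p\ot p')(1)=(p\ot p')(t).$$
So $P_t$ is a commutative algebra in the Drinfeld category of $(\p\oplus\g,\Omega_\p+t)$.

Define $T_t(V)=(V\ot P_t)^{\gh}[[\hbar]]=V[[\hbar]]$, the maps $T_t(\psi)$ and the product as for $T$,
using $m$ and the inclusion $A\subset P_t$ in place of $m_P$ and $\kappa$. Since $\g$ kills $A$, the
proof of Proposition \ref{T}, 1) applies, with $\g$ in place of $\h$. The only change is that
the associativity constraint now takes $(s\cdot s')\cdot s''$ to
$\sum\Psi_1s\cdot(\Psi_2s'\cdot\Psi_3s'')$, where $\Psi_\g=\sum\Psi_1\ot\Psi_2\ot\Psi_3$.

As in Section \ref{proof}, the element $s=T_t(\pi')1$ defines $\g$-equivariant isomorphisms
$\iota:\omega(Y)\to T_t(Y)$. The element $D$ given by $s\cdot s=\iota(D)$ is invariant and satisfies
$$\Phi_0D^{12,3}D^{1,2}=D^{1,23}D^{2,3}\Psi_\g,$$
that is, $\Phi_0=\Psi_\g^D$. Modulo $\hbar^2$ we have $T_t(\psi)=\bar\psi$, so
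$\iota(1\ot1)=(1+\frac\hbar2r_f)(1\ot1)$, while
$$s\cdot s=1\ot1-\tfrac\hbar2\textstyle\sum\big(s(a_i)\ot e^i+s(\tau(e^i))\ot a_i\big)
=(1+\tfrac\hbar2r_f-\tfrac\hbar4t)(1\ot1).$$
Hence $D=1-\hbar t/4+O(\hbar^2)$.

Proof of 2. By \cite{EE1}, Theorem 4.2 and Section 4.4, this formula turns any twist quantization of
$r-t/2$, associated to a solution of the pentagon and hexagon equations, into a quantum
dynamical $R$-matrix quantizing $r$. Regularity follows from 1.
\hfill\qed

\medskip\noindent
{\bf Remark.} For the Alekseev-Meinrenken $r$-matrix, $J$ is holomorphic at every $\la$ such that
$\on{ad}t^\vee(\la)$ has no eigenvalue in $2\pi i\mathbb Z\setminus\{0\}$. In general, no twist
quantizing $\rho$ can be regular on a larger set than ours, since $\rho=j-j^{2,1}$.

\begin{thebibliography}{ESS}

\bibitem[AC]{AC} A. Alekseev, D. Calaque, {\it Quantization of symplectic dynamical $r$-matrices
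and the quantum composition formula}, math/0606498.

\bibitem[C]{C} D. Calaque, {\it Quantization of formal classical dynamical $r$-matrices: the
reductive case}, math/0412042.

\bibitem[DM]{DM} J. Donin, A. Mudrov, {\it Dynamical Yang-Baxter equation and quantum vector
bundles}, Comm. Math. Phys. 254 (2005).

\bibitem[Dr]{Dr} V. Drinfeld, {\it On quasitriangular quasi-Hopf algebras and a group closely
connected with $\on{Gal}(\overline{\mathbb Q}/\mathbb Q)$}, Leningrad Math. J. 2 (1991).

\bibitem[EE1]{EE1} B. Enriquez, P. Etingof, {\it Quantization of Alekseev-Meinrenken dynamical
$r$-matrices}, math/0302067.

\bibitem[EE2]{EE2} B. Enriquez, P. Etingof, {\it Quantization of classical dynamical $r$-matrices
with nonabelian base}, math/0311224.

\bibitem[EH]{EH} B. Enriquez, G. Halbout, {\it Quantization of coboundary Lie bialgebras},
Ann. of Math. 171 (2010).

\bibitem[EK]{EK} P. Etingof, D. Kazhdan, {\it Quantization of Lie bialgebras, I},
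Selecta Math. 2 (1996).

\bibitem[EN]{EN} P. Etingof, D. Nikshych, {\it Vertex-IRF transformations and quantization of
dynamical $r$-matrices}, math/0103079.

\bibitem[ESS]{ESS} P. Etingof, T. Schedler, O. Schiffmann, {\it Explicit quantization of dynamical
$r$-matrices for finite dimensional semisimple Lie algebras}, J. Amer. Math. Soc. 13 (2000).

\bibitem[H]{H} G. Halbout, {\it Quantization of $r$-$Z$-quasi-Poisson manifolds and related modified
classical dynamical $r$-matrices}, arXiv:0801.2789.

\bibitem[LS]{LS} D. Li-Bland, P. \v Severa, {\it On deformation quantization of Poisson-Lie groups
and moduli spaces of flat connections}, arXiv:1307.2047.

\bibitem[SS]{SS} \v S. Sak\'alo\v s, P. \v Severa, {\it On quantization of quasi-Lie bialgebras},
arXiv:1304.6382.

\bibitem[Se]{Se} P. \v Severa, {\it Quantization of Lie bialgebras revisited}, arXiv:1401.6164.

\bibitem[Xu]{Xu} P. Xu, {\it Quantum dynamical Yang-Baxter equation over a nonabelian base},
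math/0104071.

\end{thebibliography}

\end{document}
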